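\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\bV}{\mathbb V}
\newcommand{\bT}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ZL}{\mathcal Z^{\mathbb L}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ver}{Ver}
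\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title{Arithmetic Siegel-Weil for products of Hecke translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howard has conjectured that intersection multiplicities of Hecke translates of Kudla-Rapoport cycles are central derivatives of Whittaker functions of standard sections. On a unitary Rapoport-Zink space of dimension $n$, we show that the conjecture holds for cycles of codimensions $d_1,\ldots,d_k$ if and only if some $d_i$ is at least $n/2$. We prove a corrected formula that holds in all codimensions.

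Both results extend to residue characteristic $2$, to the exotic smooth spaces of even dimension at odd ramified primes, and to GSpin Rapoport-Zink spaces at odd primes. The method also gives a short proof of the Kudla-Rapoport conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Howard \cite{How} has conjectured an extension of the local arithmetic Siegel-Weil formula in which the Kudla-Rapoport cycles are first moved by the Hecke correspondences of Li-Rapoport-Zhang \cite{LRZ}. He proved it for two divisors of unit norm on a Rapoport-Zink space of dimension two.

We determine the codimensions for which the conjecture is true. There are counterexamples in every dimension $n\ge 3$, and we prove a corrected formula that has no exceptions.

\subsection{Howard's conjecture}\label{ss:conjecture}

Let $F'/F$ be an unramified quadratic extension of $p$-adic fields, with $p$ odd for the moment. Let $\pi$ be a uniformizer of $F$, and $q$ its residue cardinality. For $n\ge2$, let $V$ be the Hermitian space of dimension $n$ containing a self-dual lattice $\Xi$, and let $\bV$ be the other nondegenerate Hermitian space of that dimension. A linearly independent tuple $x\in\bV^d$ has a moment matrix $\tau(x)$, and determines a derived cycle $\ZL(x)$ of codimension $d$ on the $n$-dimensional Rapoport-Zink space $\cN$.

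The spherical Hecke algebra $\mathcal H(V)$ acts on Schwartz functions fixed by the stabilizer $K$ of $\Xi$. It is generated by the atomic functions $f_t^{\mathrm{atom}}$ of \cite{LRZ}, each of which has a geometric counterpart acting on cycles. Hence the free algebra $\widetilde{\mathcal H}(V)$ on these generators acts both on functions and on cycles.

Fix a partition $d_1+\cdots+d_k=n$. Suppose that the tuples $x_i\in\bV^{d_i}$ together form a basis $x$ of $\bV$, and set $T=\tau(x)$. For $f_1,\ldots,f_k\in\widetilde{\mathcal H}(V)$, put $\varphi_i=f_i*\one_{\Xi^{d_i}}$. The assertion of \cite[Conjecture 5.3.3]{How} is
\begin{equation}\label{conjecture}
\chi\big(f_1\ZL(x_1)\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}f_k\ZL(x_k)\big)
\stackrel{?}{=}\frac{W'_T(0,\varphi_1\otimes\cdots\otimes\varphi_k)}{c_V}.
\end{equation}
Here $W_T(s,\varphi)$ is the Whittaker function of the standard Siegel-Weil section attached to $\varphi$, and
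\begin{equation}\label{constant}
c_V=\log(q^2)\prod_{i=1}^n\big(1-(-q)^{-i}\big).
\end{equation}
When all $f_i=1$ this is the conjecture of Kudla-Rapoport \cite{KR}, proved by Li-Zhang \cite{LZ1}. The case $n=2$, $d_1=d_2=1$, with $x_1$ and $x_2$ of unit norm, is \cite[Theorem A]{How}.

\begin{bigtheorem}\label{thmA}
Fix a partition $d_1+\cdots+d_k=n$.
\begin{enumerate}
\item If $d_i\ge n/2$ for some $i$, then \eqref{conjecture} holds for all $x$ and all $f_1,\ldots,f_k$.
\item If $d_i<n/2$ for every $i$, there are $x$ and $f_1,\ldots,f_k$ for which the left-hand side of \eqref{conjecture} is nonzero, while $W_T(s,\varphi_1\otimes\cdots\otimes\varphi_k)$ vanishes identically.
\end{enumerate}
\end{bigtheorem}

In particular, the conjecture for $n$ divisors is true exactly when $n=2$. For an explicit counterexample with vectors of unit norm, take $n=3$ and
\begin{equation}\label{example}
T=\begin{pmatrix}1&\pi^{-1}&\pi^{-1}\\ \pi^{-1}&1&\pi^{-1}\\ \pi^{-1}&\pi^{-1}&1\end{pmatrix},
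\qquad f_1=f_2=f_2^{\mathrm{atom}},\qquad f_3=1.
\end{equation}
The left-hand side of \eqref{conjecture} is then $1$, and the right-hand side is $0$.

\subsection{The corrected formula}

For an integer $r\ge0$, let $\Xi^{[r]}\subset V^{[r]}$ be obtained from $\Xi\subset V$ by adding $r$ hyperbolic planes. Extend $\varphi\in S(V^d)$ to a function $\varphi^{[r]}$ on $(V^{[r]})^d$, using the characteristic function of the hyperbolic lattice in the new variables. The Whittaker function is characterized by
\begin{equation}\label{standard}
W_T(r,\varphi)=I_T(\varphi^{[r]}),
\end{equation}
where $I_T$ is integration over the tuples with moment matrix $T$; see \S\ref{ss:whittaker}.

The function $\varphi_i^{[r]}$ is usually not invariant under the stabilizer $K^{[r]}$ of $\Xi^{[r]}$. The correction consists of replacing it by its $K^{[r]}$-average $\varphi_i^{\langle r\rangle}$, separately for each $i$.

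\begin{bigtheorem}\label{thmB}
For any partition, any $x$, and any $f_1,\ldots,f_k$, there is a unique rational function $W_T^\natural(s)$ of $q^{-s}$ such that
\begin{equation}\label{natural}
W_T^\natural(r)=I_T\big(\varphi_1^{\langle r\rangle}\otimes\cdots\otimes\varphi_k^{\langle r\rangle}\big)
\qquad\text{for all }r\in\Z_{\ge0}.
\end{equation}
It vanishes at $s=0$, and
\[
\chi\big(f_1\ZL(x_1)\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}f_k\ZL(x_k)\big)
=\frac{1}{c_V}\cdot\frac{d}{ds}W_T^\natural(s)\Big|_{s=0}.
\]
\end{bigtheorem}

We deduce in Corollary \ref{cor:correction} that \eqref{conjecture} becomes true after adding $W_T(0,\varphi')$ to the numerator, for some $\varphi'\in S(\bV^n)$ independent of $x$. Corrections of this kind are familiar at primes of bad reduction; see \cite{KR0} and \cite{CHLZ}. Here they are needed although $\cN$ is formally smooth.

\subsection{Other Rapoport-Zink spaces}\label{ss:cases}

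We treat three families at once. In each of them $\cN$ is formally smooth, and has dimension $n\ge2$.
\begin{itemize}
\item[(U)] $F'/F$ is an unramified quadratic extension, $p$ is \emph{any} prime, $V$ is Hermitian of dimension $n$, and $\cN$ is as above.
\item[(R)] $F'/F$ is a ramified quadratic extension, $p$ is odd, $V$ is split Hermitian of even dimension $n$, and $\cN$ is the exotic smooth space of \cite{RSZ,LL}.
\item[(O)] $F'=F=\Q_p$ with $p$ odd, $V$ is a quadratic space of dimension $n+1$ with a self-dual lattice, and $\cN$ is the GSpin space of \cite{HP,Kim}.
\end{itemize}
In \S\ref{ss:hecke} we define Hecke operators on each of these spaces. The definition includes the operators of \cite{LRZ}, and also the flat closures of the correspondences on the generic fiber.

\begin{bigtheorem}\label{thmC}
Theorems \ref{thmA} and \ref{thmB} hold in each of the cases \textup{(U)}, \textup{(R)}, and \textup{(O)}, for all Hecke operators in the sense of Definition \ref{def:hecke}. The condition $d_i\ge n/2$ is to be replaced by $d_i>\nu$, where $\nu$ is the Witt index of $\bV$, and $c_V$ is the nonzero constant of Theorem \ref{thm:unit}.
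\end{bigtheorem}

The two conditions on $d_i$ agree unless $V$ is a split quadratic space of even dimension. In cases (R) and (O) we take as input the formula for $f_i=1$, due to Li-Liu \cite{LL} and Li-Zhang \cite{LZ2}. In case (U) we prove that formula as well. This removes the hypothesis $p\ne2$ from the theorem of \cite{LZ1}. Wildly ramified extensions and dyadic quadratic spaces are not treated here.

\subsection{Outline of the proof}

Special cycles of codimension at most $n/2$ have no vertical components. Their Hecke translates can therefore be computed in the generic fiber, and are linear combinations of special cycles. In \S\ref{s:analytic} we show that the functions $\varphi_i^{\langle r\rangle}$ have parallel expansions, whose coefficients are rational in $q^{-r}$ and specialize at $r=0$ to the geometric ones. At most one factor has larger codimension, and its Hecke operator can be moved onto the other factors. The intersection theory needed on formal schemes is in \S\ref{s:tools}, the geometry is in \S\ref{s:geometry}, and the main theorems are proved in \S\ref{s:ASW}.

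When $n$ is even, a Hecke operator can be moved between two cycles of codimension $n/2$. The resulting linear relations reduce the Kudla-Rapoport conjecture to rank one. This proof uses neither the uncertainty principle of \cite{LZ1} nor the global methods of \cite{Luo}.

Several ingredients have antecedents. Computing Hecke translates in the generic fiber is the method of \cite{LM} and \cite[\S7]{LRZ}, where the correspondences are finite and flat. Flatness of special cycles of small codimension is exploited by Howard-Madapusi \cite{HM}. For fixed $r$, our expansion of spherical Schwartz functions is a form of the Eichler commutation relation, and its proof follows the lattice argument behind unramified Howe duality \cite{Howe}. The interpolation in $r$ rests on the argument of \cite[\S2.4]{How}.

\subsection{Notation}

From now on we are in one of the cases of \S\ref{ss:cases}. Let $\co=\co_{F'}$, let $\mathfrak d$ be the different of $F'/F$, and let $\sigma$ generate $\mathrm{Gal}(F'/F)$. Let $\varpi$ be a uniformizer of $F'$, with $\sigma(\varpi)=-\varpi$ in case (R) and $\varpi=\pi$ otherwise.

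A \emph{form} on an $F'$-vector space is a function $Q(u)=h(u,u)$, with $h$ Hermitian, or symmetric in case (O). It may be degenerate. An $\co$-lattice $L$ is \emph{integral} if $Q(L)\subset\co_F$. It is \emph{self-dual} if it is integral and is its own dual under $Q(u+v)-Q(u)-Q(v)$. The hyperbolic lattice is
\[
\Lambda=\co\oplus\mathfrak d^{-1},\qquad Q(a,b)=\Tr_{F'/F}(a\sigma(b)).
\]
In case (R) these are the conventions of \cite{LL}.

Fix a self-dual lattice $\Xi\subset V$, and set $\Xi^{[r]}=\Xi\oplus\Lambda^r$. In all cases $\mathrm U(V)$ is the full isometry group, and $\mathcal H(V)=C_c(K\backslash\mathrm U(V)/K,\Q)$. We write $f^\vee(g)=f(g^{-1})$. The space $\bV$ is the nondegenerate space, not isometric to $V$, with the same dimension and, in case (O), the same discriminant. If $w$ and $\nu$ are the Witt indices of $V$ and $\bV$, then
\[
w+\nu=n-1,\qquad w\ge\nu,\qquad \Lambda^w\subset\Xi .
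\]

\section{Averaged representation densities}\label{s:analytic}

Our goal in this section is to express the derivative of $W_T^\natural$ in terms of classical representation densities. Throughout, $U$ is a finite dimensional $F'$-vector space with a form $Q$, and $\Isom(U,V^{[r]})$ is the set of linear maps preserving the forms. Such maps need not be injective.

\subsection{Two lemmas on lattices}

A map of lattices is \emph{primitive} if it is a split injection of $\co$-modules.

\begin{lemma}\label{lem:witt}
Let $M$ be a self-dual lattice, and $P$ a free $\co$-module of rank $d$.
\begin{enumerate}
\item If $\Lambda^d\subset M$, every integral form on $P$ is $Q\circ\iota$ for a primitive $\iota:P\to M$.
\item Suppose $\iota,\iota':P\to M$ are primitive, and $Q\circ\iota\equiv Q\circ\iota'\pmod{\pi^b}$ for some $b\ge1$. Then there is an isometry $g$ of $M$ with $g\iota\equiv\iota'\pmod{\pi^bM}$.
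\end{enumerate}
\end{lemma}

\begin{proof}
As $\Tr(\mathfrak d^{-1})=\co_F$, every integral form on $P$ can be written as $\Tr B(u,u)$ for a sesquilinear $B:P\times P\to\mathfrak d^{-1}$, upper triangular in a chosen basis. Identify $\Lambda^d$ with the sum of $P$ and the module of $\sigma$-linear maps $\ell:P\to\mathfrak d^{-1}$, so that $Q(u,\ell)=\Tr\ell(u)$. The map $u\mapsto(u,B(u,\cdot))$ proves (1).

For (2), write $Q(u+v)-Q(u)-Q(v)=\Tr\beta(u,v)$, where $\beta$ is $h$ or $2h$. The pairing $\beta:M\times M\to\mathfrak d^{-1}$ is perfect. Choose $B$ with
\[
Q(\iota'u)-Q(\iota u)=\pi^b\Tr B(u,u).
\]
Since $\iota$ is primitive, there is a $\delta:P\to M$ with $\beta(\iota u,\delta v)=B(u,v)$. Replacing $\iota$ by $\iota+\pi^b\delta$ improves the congruence of forms to one modulo $\pi^{2b}$. By iterating, we may assume $Q\circ\iota=Q\circ\iota'$. Now apply Witt's theorem, in the form \cite{First} that an isometry between direct summands of a unimodular lattice extends to the lattice. In case (R) it is applied to the skew-Hermitian form $\varpi h$. In case (U) it applies also for $p=2$, because $\Tr(\co)=\co_F$.
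\end{proof}

\begin{lemma}\label{lem:polynomial}
Let $P\subset U$ be a lattice, and let $\theta$ be a locally constant $\Q$-valued function on the space of forms on $U$. There is a polynomial in $\Q[q^{-s}]$ whose value at each $r\in\Z_{\ge0}$ is the average of $\theta(Q\circ y)$ over $y\in\Hom(P,\Lambda^r)$.
\end{lemma}

\begin{proof}
The forms $Q\circ y$ lie in the compact group of integral forms on $P$, on which $\theta$ is a finite linear combination of characters. For a character $\psi$ the average is $\gamma^r$, where $\gamma$ is the average for $r=1$. Write $y=(y_1,y_2)$ according to $\Lambda=\co\oplus\mathfrak d^{-1}$. The form $Q\circ y$ is $\co_F$-bilinear in $y_1$ and $y_2$, so the average of $\psi(Q\circ y)$ over $y_2$ is the characteristic function of an open $\co_F$-submodule. Hence $\gamma$ is a power of $q^{-1}$. The resulting polynomial has rational coefficients because its values are rational.
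\end{proof}

\subsection{Expansion in lattices}

Let $R\subset\Q(q^{-s})$ be the ring of rational functions with no pole at any $s\in\Z_{\ge0}$. Let $\cM(U)$ be the free $R$-module on symbols $[L]$, indexed by the integral lattices of full rank in $U$. Set $[L]=0$ if $L$ is not integral. An element $\xi=\sum c_L[L]$ defines functions on the sets $\Isom(U,V^{[r]})$ by
\begin{equation}\label{realization}
\xi_r(\iota)=\sum_{L\subset\iota^{-1}(\Xi^{[r]})}c_L(r).
\end{equation}
If $U=U_1\oplus U_2$, not necessarily orthogonally, we define a product by $[L_1][L_2]=[L_1\oplus L_2]$. It satisfies $(\xi\eta)_r=\xi_r\otimes\eta_r$ on $\Isom(U,V^{[r]})$.

When $\dim U\le w$, Lemma \ref{lem:witt} shows that every integral lattice occurs as $\iota^{-1}(\Xi^{[r]})$. By induction on inclusion, \emph{the function $\xi_r$ then determines all of the numbers $c_L(r)$}.

Denote by $\Av$ the operation of averaging over $K^{[r]}$.

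\begin{proposition}\label{prop:expansion}
Assume $\dim U\le w$. Let $L\subset U$ be a lattice, and let $\varphi$ be a $\Q$-valued Schwartz function on $\Hom(U,V)$. There is a unique $\xi\in\cM(U)$ such that
\[
\Av\big(\varphi\otimes\one_{\Hom(L,\Lambda^r)}\big)=\xi_r
\]
on $\Isom(U,V^{[r]})$ for every $r\ge0$.
\end{proposition}

\begin{proof}
Uniqueness was just noted. Put $\phi_r=\varphi\otimes\one_{\Hom(L,\Lambda^r)}$. Choose lattices $L_0\subset L\subset L_1=\pi^{-b}L_0$, with $b\ge1$, so that $\varphi$ is supported on $\Hom(L_0,\Xi)$ and is invariant under translation by $\Hom(L_1,\Xi)$. Then $\phi_r$ and $\Av(\phi_r)$ have the same properties with $\Xi^{[r]}$ in place of $\Xi$.

For an integral lattice $L_0\subset P\subset L_1$, let $\Omega_r(P)$ be the set of $\iota\in\Hom(U,V^{[r]})$ such that
\[
\iota^{-1}(\Xi^{[r]})\cap L_1=P
\qquad\text{and}\qquad
Q\circ\iota\equiv Q\pmod{\pi^b}\ \text{ on }L_1 .
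\]
This set is compact, open, and $K^{[r]}$-stable. By Lemma \ref{lem:witt}(1) it is nonempty for \emph{every} $r\ge0$.

We claim that $\Av(\phi_r)$ is constant on $\Omega_r(P)$. By the theory of elementary divisors we can write $P=P_1\oplus P_2$, compatibly with a decomposition of $L_1$, in such a way that $\varpi^{-1}P_1\subset L_1$ and $P_2$ is a direct summand of $L_1$. Any $\iota,\iota'\in\Omega_r(P)$ restrict to primitive maps on $P_1$. By Lemma \ref{lem:witt}(2) there is a $g\in K^{[r]}$ such that $g\iota-\iota'$ sends $P_1$ into $\pi^b\Xi^{[r]}$. It also sends $\pi^bP_2$ into $\pi^b\Xi^{[r]}$. As $L_0\subset P_1\oplus\pi^bP_2$, we obtain $g\iota-\iota'\in\Hom(L_1,\Xi^{[r]})$, which proves the claim.

The constant value is
\begin{equation}\label{ratio}
\frac{1}{\Vol(\Omega_r(P))}\int_{\Omega_r(P)}\phi_r(\iota)\,d\iota ,
\end{equation}
where we give $\Hom(L_0,\Xi^{[r]})$ volume $1$. By M\"obius inversion on the finite set of lattices between $P$ and $L_1$, the integral is a linear combination, with coefficients independent of $r$, of integrals in which the first condition defining $\Omega_r(P)$ is replaced by $\iota(P')\subset\Xi^{[r]}$. Write $\iota=(v,y)$ with $v\in\Hom(U,V)$. Each of these integrals is $[L+P':L_0]^{-2r}$ times the average of $\theta(Q\circ y)$ over $y\in\Hom(L+P',\Lambda^r)$, where $\theta(S)$ is the integral of $\varphi$ over
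\[
\{v\in\Hom(P',\Xi):Q\circ v+S\equiv Q \ (\mathrm{mod}\ \pi^b)\text{ on }L_1\}.
\]
By Lemma \ref{lem:polynomial}, the integral in \eqref{ratio} is a polynomial in $q^{-r}$. Taking $L=L_0$ and $\varphi=\one_{\Hom(L_0,\Xi)}$ shows the same for the volume, which is never zero. Thus \eqref{ratio} is given by an element of $R$.

Finally, the same M\"obius inversion expresses the characteristic function of $\Omega_r(P)$, restricted to $\Isom(U,V^{[r]})$, as a fixed linear combination of the functions $[P']_r$.
\end{proof}

Let $\mathrm U(V)$ act on $V^{[r]}$, trivially on $\Lambda^r$. For $f\in\mathcal H(V)$ and a $K$-invariant function $\phi$, set
\[
(f*\phi)(\iota)=\sum_{g\in\mathrm U(V)/K}f(g)\phi(g^{-1}\iota).
\]
When $\dim U\le w$, applying Proposition \ref{prop:expansion} to $\varphi=f*\one_{\Hom(L,\Xi)}$ gives an $R$-linear endomorphism $\xi\mapsto f\xi$ of $\cM(U)$, characterized by
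\begin{equation}\label{action}
(f\xi)_r=\Av(f*\xi_r).
\end{equation}
In particular $(f\xi)_0=f*\xi_0$. We will need the leading terms in two examples. In case (U), let $f^\circ$ be the characteristic function of the set of $g$ for which $\Xi\cap g\Xi$ has colength one in $\Xi$.

\begin{lemma}\label{lem:leading}
Assume $\dim U\le w$, and let $L\subset U$ be an integral lattice. The following hold after evaluating all coefficients at $s=0$.
\begin{enumerate}
\item In case \textup{(U)}, $f^\circ[L]$ is the sum of $[P]$ over all $P\subset L$ of colength one, plus a linear combination of lattices of volume at least $\Vol(L)$.
\item Suppose $U$ is totally isotropic, $a\ge0$, and $f$ is the characteristic function of $\{g:\pi^ag\Xi\subset\Xi\}$. Then $f[\pi^{-a}L]$ is a positive multiple of $[L]$, plus a linear combination of lattices strictly containing $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
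By \eqref{realization}, if no proper sublattice of $P$ occurs in $\xi$ at $s=0$, then the coefficient of $[P]$ is $\xi_0(\iota)$ for any $\iota$ with $\iota^{-1}(\Xi)=P$.

In (1), $(f^\circ[L])_0(\iota)$ counts the self-dual lattices $M\supset\iota(L)$ with $M\cap\Xi$ of colength one in $M$. It vanishes unless $\iota^{-1}(\Xi)$ contains a sublattice of $L$ of colength one. Hence every lattice that occurs contains such a sublattice. Now suppose $\iota^{-1}(\Xi)=P$ has colength one in $L$, and pick $y\in\iota(L)\smallsetminus\Xi$. The only possible $M$ is
\[
\co y+\{v\in\Xi:h(v,y)\in\co\}.
\]
Since $L$ is integral, this lattice is integral and contains $\iota(L)$. It has the same volume as $\Xi$, so it is self-dual, and the coefficient of $[P]$ is $1$.

In (2), the function $(f[\pi^{-a}L])_0$ is nonnegative and vanishes unless $\iota(L)\subset\Xi$. Let $\iota$ identify $L$ with the first summand of $\Lambda^d=\co^d\oplus(\mathfrak d^{-1})^d$, where $d=\dim U$. The isometry acting by $\pi^{-a}$ and $\pi^a$ on the two summands, and trivially on their orthogonal complement, shows that the value at $\iota$ is positive.
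\end{proof}

\subsection{Whittaker functions}\label{ss:whittaker}

Let $x\in\bV^n$ have nonsingular moment matrix $T$, and let $U\subset\bV$ be its span. The basis $x$ identifies $\Hom(U,V^{[r]})$ with $(V^{[r]})^n$, and $\Isom(U,V^{[r]})$ with $\tau^{-1}(T)$. Give volume $1$ to $\Xi^{[r]}$, and to the lattice of matrices of integral forms on $\co^n$. For a Schwartz function $\phi$ on $(V^{[r]})^n$, set
\[
I_T(\phi)=\frac1{\Vol(C)}\int_{\tau^{-1}(C)}\phi(v)\,dv
\]
for any sufficiently small compact open neighborhood $C$ of $T$. This is the integral of $\phi$ against a $\mathrm U(V^{[r]})$-invariant measure on $\tau^{-1}(T)$, and \eqref{standard} defines a polynomial $W_T(s,\varphi)$ in $q^{-s}$. See \cite[\S2.2 and Proposition 2.4.1]{How}; the proofs there apply in all three cases. In case (U) this polynomial is the Whittaker function of \eqref{conjecture}, by \cite[Proposition 2.5.1]{How}.

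For a lattice $L\subset U$, let $T_L$ be the moment matrix of a basis. The function $W_{T_L}(s,\one_{\Xi^n})$ is the classical density polynomial of $L$. It vanishes at $s=0$, because $U$ does not embed in $V$. Denote its derivative there by $W'(L)$.

\begin{lemma}\label{lem:derivative}
For $\xi=\sum c_L[L]\in\cM(U)$ there is a $W_T(s,\xi)\in R$ with $W_T(r,\xi)=I_T(\xi_r)$ for all $r\ge0$. It vanishes at $s=0$, and
\[
W_T'(0,\xi)=\sum_Lc_L(0)W'(L).
\]
\end{lemma}

\begin{proof}
Let $xg$ be a basis of $L$. The map $v\mapsto vg$ scales volumes in $(V^{[r]})^n$ by $|\det g|_{F'}^{\dim V+2r}$, and volumes of sets of moment matrices by $|\det g|_{F'}^{\dim V}$. Therefore
\[
I_T([L]_r)=|\det g|_{F'}^{-2r}\,W_{T_L}(r,\one_{\Xi^n}).
\]
The claims follow because the last factor vanishes at $r=0$.
\end{proof}

Suppose $U=U_1\oplus U_2$, and $\phi_i$ is a $K$-invariant Schwartz function on $\Isom(U_i,V^{[r]})$. The invariance of $I_T$ gives
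\begin{equation}\label{adjoint}
\begin{aligned}
I_T\big((f*\phi_1)\otimes\phi_2\big)&=I_T\big(\phi_1\otimes(f^\vee*\phi_2)\big),\\
I_T\big(\Av(\phi_1)\otimes\phi_2\big)&=I_T\big(\phi_1\otimes\Av(\phi_2)\big).
\end{aligned}
\end{equation}

Now divide $x$ into tuples $x_i\in\bV^{d_i}$, numbered so that $d_1$ is largest, and let $L_i$ be the lattice spanned by $x_i$. Fix $f_1,\ldots,f_k\in\mathcal H(V)$, and put $\varphi_i=f_i*\one_{\Xi^{d_i}}$. Define
\begin{equation}\label{xi}
\xi=\begin{cases}
(f_1[L_1])\cdots(f_k[L_k])&\text{if }d_1\le\nu,\\[2pt]
[L_1]\cdot f_1^\vee\big((f_2[L_2])\cdots(f_k[L_k])\big)&\text{if }d_1>\nu.
\end{cases}
\end{equation}
An empty product is the class of the zero lattice. Since $d_1>\nu$ is equivalent to $n-d_1\le w$, Hecke functions are applied here only on spaces of dimension at most $w$.

\begin{proposition}\label{prop:analytic}
The function $W_T^\natural(s)=W_T(s,\xi)$ satisfies \eqref{natural}. If $d_1>\nu$, then
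\[
W_T'(0,\varphi_1\otimes\cdots\otimes\varphi_k)=W_T'(0,\xi).
\]
\end{proposition}

\begin{proof}
On isometric maps we have $\varphi_i^{[r]}=f_i*[L_i]_r$ and $\varphi_i^{\langle r\rangle}=\Av(f_i*[L_i]_r)$. If $d_1\le\nu$, the first claim is therefore immediate from \eqref{action}.

Suppose $d_1>\nu$, and put $\eta=(f_2[L_2])\cdots(f_k[L_k])$. Both $\eta_r$ and $[L_1]_r$ are $K^{[r]}$-invariant. By \eqref{adjoint}, the right-hand side of \eqref{natural} is
\[
I_T\big(\Av(f_1*[L_1]_r)\otimes\eta_r\big)
=I_T\big([L_1]_r\otimes\Av(f_1^\vee*\eta_r)\big)=I_T(\xi_r).
\]
Next put $\varphi=f_1^\vee*(\varphi_2\otimes\cdots\otimes\varphi_k)$. Proposition \ref{prop:expansion} provides a $\zeta$ with $\zeta_r=\Av(\varphi^{[r]})$, and \eqref{adjoint} gives
\[
W_T(s,\varphi_1\otimes\cdots\otimes\varphi_k)=W_T(s,[L_1]\zeta).
\]
The functions $\zeta_0$ and $(f_1^\vee\eta)_0$ are both restrictions of $\varphi$. As $n-d_1\le w$, the coefficients of $\zeta$ and $f_1^\vee\eta$ agree at $s=0$. Now apply Lemma \ref{lem:derivative}.
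\end{proof}

\section{Tools from intersection theory}\label{s:tools}

We need a dimension filtration on $K$-groups that is respected by products and by correspondences. A line bundle on a formal scheme need not have a meromorphic section, so we build first Chern classes into the definition. The arguments are then the usual ones of excess intersection theory \cite{Fulton}.

Let $W$ be the completed maximal unramified extension of $\co$, with residue field $\bar k$. All formal schemes are separated and locally formally of finite type over $W$. A morphism is \emph{projective} if it is adic and proper, and has a relatively ample line bundle. Over an affine open $\Spf(A)$ it is the completion of a projective $A$-scheme. Blow-ups, Grassmannians, and closures are formed on these schemes. They glue because the restriction maps between the rings $A$ are flat.

\subsection{The dimension filtration}

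The \emph{dimension} of a coherent sheaf is the largest Krull dimension of its completed stalks at closed points. For $\fX$ quasi-compact, let $G(\fX)$ be the Grothendieck group of coherent sheaves, tensored with $\Q$. Let $G_{\le j}(\fX)$ be the span of the classes
\[
\phi_*\big((1-[\mathcal L_1])\cdots(1-[\mathcal L_a])[\cF]\big),
\]
where $a\ge0$, the map $\phi:\fY\to\fX$ is projective, the $\mathcal L_i$ are line bundles on $\fY$, and $\cF$ is a coherent sheaf on $\fY$ of dimension at most $j+a$. For general $\fX$, take inverse limits over quasi-compact open subsets. Projective pushforward preserves the filtration. All statements below reduce to the quasi-compact case.

\begin{lemma}\label{lem:bundles}
\textup{(1)} If $\cE$ is a vector bundle of rank $e$, then multiplication by $[\cE]-e$ sends $G_{\le j}$ to $G_{\le j-1}$, and multiplication by $\lambda_{-1}(\cE)=\sum(-1)^i[\wedge^i\cE]$ sends $G_{\le j}$ to $G_{\le j-e}$.

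\textup{(2)} If $\fX$ is a scheme of finite type over some $W/\varpi^\ell W$, then $G_{\le-1}(\fX)=0$.
\end{lemma}

\begin{proof}
For the projective bundle $\rho:\mathbb P(\cE)\to\fX$ we have $\rho^*G_{\le j}\subset G_{\le j+e-1}$ and
\[
\alpha=\rho_*\big((1-[\co(-1)])^{e-1}\rho^*\alpha\big).
\]
So $\rho_*$ maps $G_{\le j}$ onto $G_{\le j}$. By iteration and the projection formula we may assume that $\cE$ is filtered by line bundles, and then (1) is clear. In (2) every $\fY$ is a scheme of finite type, on which multiplication by $1-[\mathcal L]$ lowers the dimension of supports.
\end{proof}

\begin{lemma}\label{lem:gysin}
Let $\fX'\subset\fX$ be a regular closed immersion of codimension $c$. Let $\fY\to\fX$ be a morphism, and let $\cF$ be a coherent sheaf on $\fY$ of dimension at most $j$. Then
\[
\sum_i(-1)^i[\Tor_i^{\co_\fX}(\cF,\co_{\fX'})]\in G_{\le j-c}(\fY\times_\fX\fX').
\]
\end{lemma}

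\begin{proof}
Let $\mathcal I\subset\co_\fY$ be the ideal of the fiber product. If $\mathcal I\cF=0$, the class is $[\cF]$ times $\lambda_{-1}$ of the conormal bundle, and Lemma \ref{lem:bundles} applies. By d\'evissage the claim holds whenever a power of $\mathcal I$ kills $\cF$.

In general, let $b:\widetilde\fY\to\fY$ be the blow-up of $\mathcal I$, with exceptional divisor $E$, and let $\widetilde\cF$ be the strict transform of $\cF$. The class $[\cF]-b_*[\widetilde\cF]$ is a combination of sheaves of dimension at most $j$ killed by a power of $\mathcal I$. By the projection formula it remains to treat $\widetilde\cF$.

Locally, the pullback of the Koszul resolution of $\co_{\fX'}$ is isomorphic to the Koszul complex of $(t,0,\ldots,0)$, where $t$ is an equation of $E$. Thus $\cE=\Tor_1(\co_{\widetilde\fY},\co_{\fX'})$ is a vector bundle of rank $c-1$ on $E$. As $t$ is injective on $\widetilde\cF$, the product map
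\[
\wedge^i\cE\otimes\widetilde\cF\to\Tor_i(\widetilde\cF,\co_{\fX'})
\]
is an isomorphism. The class is therefore $\lambda_{-1}(\cE)[\widetilde\cF|_E]$, and $\widetilde\cF|_E$ has dimension at most $j-1$.
\end{proof}

Now let $\cN$ be formally smooth of relative dimension $n-1$ over $W$. For projective morphisms $\fY_1,\fY_2\to\cN$, the derived tensor product over $\cN$ defines a pairing $G(\fY_1)\times G(\fY_2)\to G(\fY_1\times_\cN\fY_2)$.

\begin{proposition}\label{prop:product}
This pairing sends $G_{\le i}\times G_{\le j}$ to $G_{\le i+j-n}$.
\end{proposition}

\begin{proof}
The pairing commutes with projective pushforward and with twisting by line bundles. It therefore suffices to treat sheaves $\cF_1$ and $\cF_2$ of dimensions at most $i$ and $j$. We may assume each is either flat over $W$ or killed by $\varpi$.

Consider their derived exterior product on $\fY_1\times_W\fY_2$. If both are killed by $\varpi$, its two homology sheaves are isomorphic and its class is zero. Otherwise it is a sheaf of dimension at most $i+j-1$. The product over $\cN$ is its derived pullback along the diagonal $\cN\subset\cN\times_W\cN$, a regular immersion of codimension $n-1$. Apply Lemma \ref{lem:gysin}.
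\end{proof}

\subsection{Generic ranks}

A \emph{classical point} of a formal scheme is a point of its rigid generic fiber with values in an algebraic closure of $W[1/\pi]$. If the generic fiber is smooth, a class in $G$ has a \emph{rank} at each classical point, namely its generic rank over the local ring there.

\begin{lemma}\label{lem:rank}
Let $\cZ\subset\cN$ be a closed formal subscheme. Assume that its generic fiber is smooth of pure codimension $d$, and that its special fiber has dimension less than $n-d$. If $\alpha\in G(\cZ)$ has rank zero at every classical point, then $\alpha\in G_{\le n-d-1}(\cZ)$.
\end{lemma}

\begin{proof}
We may assume $\alpha=[\cF_1]-[\cF_2]$. Over each affine open $\Spf(A)\subset\cZ$, let $Y\subset\Spec(A)$ be the union of the special fiber and the locus where some $\cF_i$ is not locally free. It has dimension less than $n-d$. On its complement the two sheaves are locally free of the same rank, and so define a section of
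\[
\coprod_e\mathrm{Gr}_e(\cF_1)\times\mathrm{Gr}_e(\cF_2),
\]
where $\mathrm{Gr}_e$ classifies locally free quotients of rank $e$. The closures of these sections give a projective morphism $b:\cZ'\to\cZ$ with $\dim\cZ'\le n-d$.

Let $\cE_i$ be the universal quotient of $b^*\cF_i$. Then $[\cF_i]-b_*[\cE_i]$ is a combination of sheaves supported on $Y$, while $[\cE_1]-[\cE_2]\in G_{\le n-d-1}(\cZ')$ by Lemma \ref{lem:bundles}.
\end{proof}

\section{Hecke translates of special cycles}\label{s:geometry}

In this section we show that, in codimension at most $w$, Hecke operators act on special cycles by the rule \eqref{action} at $r=0$. The main result is Theorem \ref{thm:eichler}.

\subsection{Special cycles}

In case (U), $\cN$ is the space of \cite[\S5.1]{How}, classifying principally polarized strict $\co_F$-modules $X$ with an $\co$-action of signature $(1,n-1)$ and a framing. With the duality of \cite{Faltings}, the definition makes sense for $p=2$. In case (R), $\cN$ is the space of \cite[\S2.1]{LL}. In both cases it is a closed formal subscheme of the space of quasi-isogenies of \cite[Theorem 2.16]{RZ}, and $\bV$ is the space of $\co$-linear quasi-homomorphisms from the reduction of a canonical lift $X_0$ to the framing object.

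In case (O), we take for $\cN$ the union of the components $\mathrm{RZ}^{(0)}$ and $\mathrm{RZ}^{(1)}$ of the GSpin space of \cite{HP}, so that $\cN\cong p^\Z\backslash\mathrm{RZ}$. Here $\bV$ is the space of special quasi-endomorphisms of the framing object. We speak of \emph{special homomorphisms} in all three cases.

For a lattice $L\subset\bV$ of any rank, $\cZ(L)\subset\cN$ is the locus where all elements of $L$ lift to homomorphisms. It is empty unless $L$ is integral. By Grothendieck-Messing theory, $\cN$ is formally smooth of relative dimension $n-1$, and $\cZ(x)$ is locally cut out by one equation for each $x\in\bV$. See \cite[\S\S2--3]{KR}, \cite[\S2]{LL}, and \cite[\S4]{LZ2}. In case (U) the arguments use only square-zero thickenings and are valid for $p=2$; for the deformation theory of strict modules see \cite[Appendix B]{Fargues}. For $x\in\bV^d$, the class $\ZL(x)$ is the product of the classes $[\co_{\cZ(x_i)}]$.

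\begin{proposition}\label{prop:known}
\textup{(1)} The reduced scheme $\cN^{\mathrm{red}}$ has dimension at most $\nu$.

\textup{(2)} If $L\subset\bV$ is nondegenerate of rank $n$, then $\cZ(L)$ is a proper scheme over some $W/\varpi^\ell W$. The number $\Int(L)=\chi(\ZL(x))$ is the same for all bases $x$ of $L$.
\end{proposition}

For $p$ odd, (1) follows from the Bruhat-Tits stratifications of \cite{VW,Wu,HP}, and both parts can be found in \cite[\S2]{LZ1}, \cite[\S2]{LL}, and \cite[\S\S4--5]{LZ2}. The case $p=2$ is proved in \S\ref{ss:two}.

\subsection{Cycles of small codimension}\label{ss:small}

Fix $z\in\cN(\bar k)$, and set
\[
A=\widehat\co_{\cN,z}/\varpi\cong\bar k[[t_1,\ldots,t_{n-1}]].
\]
The universal $p$-divisible group algebraizes over $\Spec(A)$. Given a map from $A$ to an algebraically closed field $\kappa$, let $X$ be its pullback, $\bD$ the relative covariant Dieudonn\'e module, and $\Ver$ the Verschiebung. Let $W_\kappa$ be the complete unramified extension of $W$ with residue field $\kappa$. We define a $W_\kappa$-lattice $\bL$, a semilinear automorphism $\bF$ of $\bL[1/\pi]$, and a hyperplane $H\subset\bL/\varpi\bL$.
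\begin{itemize}
\item[(U)] Write $\bD=\bD_0\oplus\bD_1$, with $\bD_0/\Ver\bD_1$ of length one. Take $\bL=\bD_0$ and $\bF=\pi\Ver^{-2}$, and let $H$ be the image of $B=\Ver\bD_1$. The signature condition says that $B$ and $\bF B$ have colength one in $\bL$.
\item[(R)] Take $\bL=\bD$ and $\bF=\varpi\Ver^{-1}$, and let $H$ be the image of $\{v\in\bD:\varpi v\in\Ver\bD\}$. The wedge and spin conditions say that $\varpi$ has rank one on $\Lie X$.
\item[(O)] Take for $\bL\subset\End(\bD)$ the self-dual crystalline realization of $\Xi$, with its Frobenius, and let $H=\Fil^0$. Then $H^\perp=\Fil^1$ is a line in $H$.
\end{itemize}
In each case $\bL$ and $\bF\bL$ have the same volume, and $(\bL+\bF\bL)/\bL$ has length at most one. The group $X$ is isoclinic exactly when all slopes of $\bF$ are zero. The special homomorphisms over $\kappa$ are the $\bF$-fixed vectors of $\bL$ that reduce into $H$. This last condition is automatic if $\bF\bL\ne\bL$; in case (U) the reason is that then $\bL\cap\bF\bL=\bF B$.

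\begin{lemma}\label{lem:tangent}
Let $\mathfrak p\subset A$ be a prime containing the ideal of $\cZ(L)$, and suppose $A\to\kappa$ factors through $A/\mathfrak p$. Then $\dim A/\mathfrak p$ is at most the codimension in $H$ of the span of $L$, or of the span of $L$ and $H^\perp$ in case \textup{(O)}.
\end{lemma}

\begin{proof}
A derivation $\sum a_i\partial/\partial t_i:A\to\kappa$ defines a deformation of $X$ to $\kappa[\epsilon]$, classified by a map $\theta:\Fil X\to\Lie X$ out of the Hodge filtration. The assignment of $\theta$ to the derivation is injective, being the base change of a map of free $A$-modules that is injective at the closed point.

The map $\theta$ induces a map from $H$ to the line $(\bL/\varpi\bL)/H$, and is determined by it. In case (U) this is because the polarization makes the two graded pieces of $\theta$ dual to each other. In case (O) it is the description of the tangent space of the quadric local model, and the induced map kills $H^\perp$; see \cite[\S\S4--5]{MP}. In case (R), multiplication by $\varpi$ identifies $H$ with the hyperplane $\Fil X\cap\varpi(\bD/\pi\bD)$ of $\Fil X$. As $\varpi$ has constant rank one on the Lie algebra of the deformation, $\theta$ maps this hyperplane to the line $\varpi\Lie X$. The polarization divided by $\varpi$ is a perfect symmetric pairing, which turns $\theta$ into an alternating form on $\Fil X$. An alternating form whose radical contains a hyperplane is zero.

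The derivations that kill $\mathfrak p$ form a space of dimension at least $\dim A/\mathfrak p$, since the Jacobian matrix of $\mathfrak p$ has rank at most the height of $\mathfrak p$. Every element of $L$ lifts along such a derivation, and so is killed by the induced map on $H$.
\end{proof}

\begin{proposition}\label{prop:dimension}
Let $L\subset\bV$ be a lattice of rank $d$, possibly degenerate. The generic fiber of $\cZ(L)$ is smooth of pure codimension $d$, or empty. The special fiber has dimension at most $\max(n-1-d,\dim\cN^{\mathrm{red}})$.
\end{proposition}

\begin{proof}
The period morphism \cite{RZ,Kim} is an \'etale map from the generic fiber of $\cN$ to the variety of hyperplanes in $\bV\otimes W[1/\pi]$; in case (O) we allow only the orthogonal complements of isotropic lines. It sends $\cZ(L)$ into the subvariety of hyperplanes containing $L$. This subvariety is smooth of codimension $d$, except in case (O) at isotropic lines in the span of $L$. Such lines are not in the image, as the subisocrystal spanned by $L$ would have slope zero and positive Hodge degree, contradicting weak admissibility. Since $\cZ(L)$ is locally defined by $d$ equations, the first claim follows.

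For the second, let $\mathfrak p\subset A$ be a prime defining a closed subset of $\cZ(L)$ not contained in $\cN^{\mathrm{red}}$. Enlarge $L$ to the largest lattice in its span whose cycle contains this subset. Choose an arc $A/\mathfrak p\to\bar k[[t]]$ contained neither in $\cN^{\mathrm{red}}$ nor in any of the finitely many $\cZ(L')$ with $L\subsetneq L'\subset\varpi^{-1}L$. Let $\kappa$ be an algebraic closure of $\bar k((t))$.

The group $X$ over $\kappa$ is not isoclinic. Otherwise the group over $\bar k[[t]]$ would be isogenous to a constant one \cite[\S\S2--3]{OZ}. By rigidity its framing would extend over the reduced scheme $\Spec\bar k[[t]]$, and the arc would lie in $\cN^{\mathrm{red}}$.

In particular $\bF\bL\neq\bL$, so the special homomorphisms over $\kappa$ form the module $\bL^{\bF}$ of all fixed vectors. The lattice $L$ is saturated in $\bL^\bF$. Indeed, a homomorphism over $\bar k[[t]]$ that is divisible by $\varpi$ over $\kappa$ kills the $\varpi$-torsion by flatness, and so is divisible by $\varpi$ over $\bar k[[t]]$.

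Let $\bL_0$ be the intersection of $\bL$ with the slope zero part. If $\bF\bL_0\not\subset\bL_0$, then $\bL+\bF\bL=\bL+\bF\bL_0$, and so $\bF$ preserves $\bL/\bL_0$. All slopes would then be nonnegative. As their sum is zero they would all vanish, which is not the case. Hence $\bF\bL_0=\bL_0$, and $\bL_0=\bL^\bF\otimes W_\kappa$ is a direct summand of $\bL$. It follows that $L$ spans a subspace of $H$ of dimension $d$.

In case (O) the Hodge slopes of $\bL$ are $-1,0,\ldots,0,1$, so the negative Newton slopes add up to $-1$. Both ends of the slope zero segment of the Newton polygon thus lie on the Hodge polygon. By the Newton-Hodge decomposition \cite[Theorem 1.6.1]{Katz}, $\bL$ is the sum of its parts of negative, zero, and positive slope. Therefore $\bL_0$ is self-dual, and its image in $H$ does not contain $H^\perp$.

In all cases Lemma \ref{lem:tangent} now gives $\dim A/\mathfrak p\le n-1-d$.
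\end{proof}

\begin{corollary}\label{cor:flat}
If $d\le w$, then $\cZ(L)$ satisfies the hypotheses of Lemma \ref{lem:rank}, and $\ZL(x)=[\co_{\cZ(L)}]$ for every basis $x$ of $L$.
\end{corollary}

\begin{proof}
We have $\dim\cN^{\mathrm{red}}\le\nu\le n-1-d$. Thus $\cZ(L)$ has codimension $d$ in the regular formal scheme $\cN$, and its $d$ local equations form a regular sequence.
\end{proof}

\subsection{Residue characteristic two}\label{ss:two}

We prove Proposition \ref{prop:known} in case (U), by arguments that do not depend on $p$.

\begin{proof}[Proof of \textup{(1)}]
The lattice argument is that of Vollaard \cite{Vol}. Let $\mathfrak p\subset A$ define a component of $\cN^{\mathrm{red}}$, and let $\kappa$ be an algebraic closure of its residue field. The framing identifies $\bL[1/\pi]$ with $\bV\otimes W_\kappa$, and the component lies in $\cZ(P)$ for the full lattice $P=B\cap\bV$.

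Put $B_i=B\cap\bF B\cap\cdots\cap\bF^iB$. Each of these lattices has colength one in the preceding one, until the chain stops at $B_e=P\otimes W_\kappa$. Lemma \ref{lem:tangent} gives $\dim A/\mathfrak p\le e$. We may assume $e\ge1$.

The polarization makes $\bL$ the dual of $B$. Hence $P^\vee\otimes W_\kappa=\sum_j\bF^j\bL$, and $P^\vee/P$ has length $2e+1$. On the other hand,
\[
\bL=B+\bF B\qquad\text{and}\qquad B_{i-1}=B_i+\bF^{-1}B_i\quad\text{for }1\le i<e.
\]
So $(P^\vee/P)\otimes W_\kappa$ is generated by the translates under $\bF^\Z$ of $B_{e-1}/B_e$, and is killed by $\pi$. Therefore $2e+1\le n$, which means $e\le\nu$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Over $\cZ(L)$, a basis of $L$ defines an isogeny $X_0^n\to X$ of fixed degree. Taking its kernel embeds $\cZ(L)$ as a closed formal subscheme of a projective formal scheme over $W$. The generic fiber is empty because $X_0^n$ has the wrong signature. This proves the first claim.

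The map $X\mapsto X\times X_0$ identifies $\cN$ with the divisor of a vector of norm one in the space of dimension $n+1$, compatibly with the divisors $\cZ(x)$ for $x\in\bV$. So $\chi(\ZL(x))$ is unchanged if we append an orthogonal vector of norm one, and we may assume $n\ge4$. By Corollary \ref{cor:flat}, the product of two of the divisors then depends only on the lattice spanned by the two vectors. Changes of basis involving only two vectors generate $\mathrm{GL}_n(\co)$.
\end{proof}

\subsection{Hecke correspondences}\label{ss:hecke}

We use the standard description of the generic fiber by Tate modules; see \cite[Chapter 5]{RZ} and \cite[\S7]{Kim}. A classical point $z$ of $\cN$ determines a self-dual lattice $\Xi_z$ in a space $V_z$, isometric to $\Xi\subset V$. It is $\Hom_\co(T_pX_0,T_pX_z)$ in the unitary cases, and is a direct summand of $\End(T_pX_z)$ in case (O). The classical points related to $z$ by a quasi-isogeny compatible with the framings are indexed by the self-dual lattices $M\subset V_z$. Call them $z_M$.

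Suppose $z\in\cZ(L_0)$, and let $U$ be the span of $L_0$. Passing to Tate modules gives $\iota_z\in\Isom(U,V_z)$, and Tate's full faithfulness theorem shows that for every lattice $L\subset U$,
\begin{equation}\label{tate}
z_M\in\cZ(L)\iff\iota_z(L)\subset M.
\end{equation}

Let $\cT_a\subset\cN\times_W\cN$ be the locus on which the quasi-isogeny given by the two framings, and its inverse, become isogenies after multiplication by $\pi^a$. Over either factor, $\cT_a$ is closed in the scheme of finite locally free subgroups of $X[\pi^{2a}]$. The projections $p_1,p_2:\cT_a\to\cN$ are therefore projective. On generic fibers they are finite and unramified, with fibers of locally constant cardinality, and hence are finite \'etale.

\begin{definition}\label{def:hecke}
A \emph{Hecke correspondence of type $f\in\mathcal H(V)$} is a class $\cK\in G_{\le n}(\cT_a)$ whose rank at $(z,z_M)$ is $f(g)$ whenever $(\Xi_z,M)$ is isometric to $(\Xi,g\Xi)$. The rank is understood to be zero outside $\cT_a$. It acts by
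\[
\alpha\mapsto p_{1*}(\cK\cdot\alpha),
\]
the product being taken over $\cN$ using $p_2$. A \emph{Hecke operator} is a $\Q$-linear combination of composites of these. Its type is the corresponding combination of convolutions.
\end{definition}

Every type occurs. For the characteristic function of a double coset, one may take the structure sheaf of the flat closure of the corresponding part of the generic fiber of $\cT_a$, for $a\gg0$.

To compare with \cite{LRZ} and \cite{How}, we map $K_0^{\cZ}(\cN)$ to $G(\cZ)$ by taking the alternating sum of cohomology sheaves. This is compatible with products, pushforwards, and Euler characteristics.

\begin{lemma}\label{lem:atomic}
In the setting of \S\ref{ss:conjecture}, every element of $\widetilde{\mathcal H}(V)$ acts by a Hecke operator whose type is its image in $\mathcal H(V)$.
\end{lemma}

\begin{proof}
The atomic operator of \cite[\S5.5]{LRZ} is the composite of the operators defined by $\cN^{[0,t]}\subset\cN\times\cN^{[t]}$ and by its transpose $\cN^{[t,0]}$. Here $\cN^{[t]}$ and $\cN^{[0,t]}$ are Rapoport-Zink spaces of parahoric level, and are regular of dimension $n$. By flat base change and the projection formula, the composite is given by the derived intersection
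\[
(\cN^{[0,t]}\times\cN)\cap^{\mathbb L}(\cN\times\cN^{[t,0]})
\quad\text{in}\quad\cN\times\cN^{[t]}\times\cN,
\]
pushed forward along a projective morphism to some $\cT_a$. Both factors have dimension $2n-1$ and are regularly immersed of codimension $n-1$. The class lies in $G_{\le n}$ by Lemma \ref{lem:gysin}. On generic fibers all projections are \'etale, so the rank at $(z,z_M)$ is the number of vertex lattices of type $t$ in $\Xi_z\cap M$. This count defines $f_t^{\mathrm{atom}}$.
\end{proof}

For a subspace $U\subset\bV$ of dimension $d$, set
\[
\cA(U)=\varinjlim_L\ G_{\le n-d}(\cZ(L))\big/G_{\le n-d-1}(\cZ(L)),
\]
the limit being over smaller and smaller lattices $L\subset U$. Proposition \ref{prop:product} gives products $\cA(U_1)\times\cA(U_2)\to\cA(U_1\oplus U_2)$, and shows that $\ZL(x)$ defines a class in $\cA(U)$ for any basis $x$ of $U$. It also shows that Hecke operators act on $\cA(U)$, since $p_1$ maps $p_2^{-1}\cZ(L)$ into $\cZ(\pi^{2a}L)$.

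If $U$ is nondegenerate of dimension $n$, then $\chi$ is well defined on $\cA(U)$ by Lemma \ref{lem:bundles}(2). If moreover $U=U_1\oplus U_2$ and $\alpha_i\in\cA(U_i)$, the projection formula gives
\begin{equation}\label{geometric adjoint}
\chi(\bT\alpha_1\cdot\alpha_2)=\chi(\alpha_1\cdot\bT^\vee\alpha_2).
\end{equation}
Here $\bT^\vee$ is the transpose of $\bT$, and has type $f^\vee$ if $\bT$ has type $f$.

When $\dim U\le w$, we attach to $\xi=\sum c_L[L]\in\cM(U)$ the class
\[
\cZ(\xi)=\sum_Lc_L(0)[\co_{\cZ(L)}]\in\cA(U).
\]
It depends only on the function $\xi_0$. By Corollary \ref{cor:flat}, $\cZ(\xi\eta)=\cZ(\xi)\cZ(\eta)$ as long as the total dimension is at most $w$.

\begin{theorem}\label{thm:eichler}
Assume $\dim U\le w$. If $\bT$ is a Hecke operator of type $f$, then $\bT\cZ(\xi)=\cZ(f\xi)$ for every $\xi\in\cM(U)$.
\end{theorem}

\begin{proof}
As $(f\xi)_0=f*\xi_0$, the assertion is stable under composition and linear combinations. We may therefore assume that $\bT$ is given by one correspondence $\cK$ on $\cT_a$, and that $\xi=[L]$. Choose $L_0\subset\pi^{2a}L$ so small that both sides are represented by classes on $\cZ(L_0)$. By Lemma \ref{lem:rank} and Corollary \ref{cor:flat}, it suffices to compare their ranks at a classical point $z\in\cZ(L_0)$.

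The generic fibers of $p_2^{-1}\cZ(L)\subset p_1^{-1}\cZ(L_0)$ are smooth of the same dimension, so the first is open and closed in the second. It is thus finite \'etale over the generic fiber of $\cZ(L_0)$, and at its classical points $\cK\cdot[\co_{\cZ(L)}]$ has the same rank as $\cK$. Identify $\Xi_z$ with $\Xi$. By \eqref{tate}, the rank of $\bT[\co_{\cZ(L)}]$ at $z$ is
\[
\sum_{\substack{g\in\mathrm U(V)/K\\ \iota_z(L)\subset g\Xi}}f(g)=(f[L])_0(\iota_z).
\]
Likewise $[\co_{\cZ(P)}]$ has rank $[P]_0(\iota_z)$ at $z$, for every $P\supset L_0$. Hence $\cZ(f[L])$ also has rank $(f[L])_0(\iota_z)$.
\end{proof}

\section{Arithmetic Siegel-Weil}\label{s:ASW}

We now combine the analytic and geometric calculations. Throughout this section $U\subset\bV$ is nondegenerate of dimension $n$. For $\xi=\sum c_L[L]\in\cM(U)$, put $\Int(\xi)=\sum c_L(0)\Int(L)$.

\subsection{The unit element}

\begin{theorem}\label{thm:unit}
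There is a nonzero constant $c_V$, depending only on $V$, such that
\[
W'(L)=c_V\Int(L)
\]
for every nondegenerate lattice $L\subset\bV$ of rank $n$. In case \textup{(U)} it is given by \eqref{constant}.
\end{theorem}

In case (R) this is the main theorem of \cite[\S2]{LL}. In case (O) it is \cite[Theorem 1.2.1]{LZ2}, applied to the two isomorphic components of $\cN$. In case (U) with $p$ odd it is \cite[Theorem 1.2.1]{LZ1}. The following proof covers case (U) for all $p$.

\begin{proof}
Let $D(L)=\Int(L)-W'(L)/c_V$. This depends only on the isometry class of $L$, and vanishes unless $L$ is integral. An integral lattice has an orthogonal basis with norms $\pi^{a_1},\ldots,\pi^{a_n}$. Its \emph{valuation} $\sum a_i$ is odd.

The quotient $W'(L)/c_V$ is the derived density of \cite[\S3]{LZ1}, a section in which $p=2$ is allowed. It is unchanged by adding an orthogonal vector of norm one, and equals $(v+1)/2$ on a lattice of rank one and valuation $v$. The same is true of $\Int(L)$, by \S\ref{ss:two} and Gross's theorem on endomorphisms of canonical lifts \cite{Gross}. Hence
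\begin{equation}\label{base}
\Int(L)=\frac{v+1}{2}\quad\text{and}\quad D(L)=0\qquad\text{if }(a_i)=(0,\ldots,0,v).
\end{equation}
We may also assume that $n$ is even, so that $w=n/2$.

We use induction on the valuation $v$, the case $v=1$ being \eqref{base}. Suppose $v\ge3$, and let $L$ be integral of valuation $v-2$. For any decomposition $L=L_1\oplus L_2$ into submodules of rank $w$, Theorem \ref{thm:eichler} and \eqref{geometric adjoint} show that $\Int$ takes the same value on
\[
(f^\circ[L_1])[L_2]\qquad\text{and}\qquad[L_1](f^\circ[L_2]).
\]
By \eqref{adjoint}, so does $W'_T(0,\cdot)$. Lemmas \ref{lem:leading}(1) and \ref{lem:derivative}, together with the induction hypothesis, now give
\begin{equation}\label{radon}
\sum_{P_1\subset L_1}D(P_1\oplus L_2)=\sum_{P_2\subset L_2}D(L_1\oplus P_2),
\end{equation}
where the sums are over sublattices of colength one.

The sublattices of colength one in $L$ correspond to the lines in $\Hom(L,\co/\pi)$, so we may regard $D$ as a function on these lines. By \eqref{radon}, it has equal sums over any two complementary subspaces of dimension $w$. Any two subspaces of dimension $w$ have a common complement. Hence all of these sums have the same value $S$. Let $N_1>N_2$ be the numbers of such subspaces containing one given line, and two given lines. Summing over the subspaces that contain a line $\ell$, we find
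\[
N_1S=(N_1-N_2)D(\ell)+N_2\sum_{\ell'}D(\ell').
\]
So $D(\ell)$ is independent of $\ell$. In other words, $D$ agrees on any two lattices of valuation $v$ that have colength one in a common integral lattice.

It follows that $D$ is unchanged by two moves on $(a_1,\ldots,a_n)$. We may subtract $2$ from an entry $a_i\ge2$ and add $2$ to another entry. We may also replace a pair of entries $(1,1)$ by $(0,2)$, since both types occur with colength one in $\Lambda$. Number the entries so that $a_n$ is odd. The first move reduces every other entry to $0$ or $1$, and the number of ones among them is then even. Using both moves we reach $(0,\ldots,0,v)$, where $D$ vanishes by \eqref{base}.
\end{proof}

\subsection{The intersection formula}

The next theorem, together with Lemma \ref{lem:atomic}, proves Theorem \ref{thmA}(1), Theorem \ref{thmB}, and the corresponding parts of Theorem \ref{thmC}.

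\begin{theorem}\label{thm:main}
Let $x=(x_1,\ldots,x_k)\in\bV^n$, with $x_i\in\bV^{d_i}$, have nonsingular moment matrix $T$. Let $\bT_i$ be a Hecke operator of type $f_i$, and put $\varphi_i=f_i*\one_{\Xi^{d_i}}$. Then $W_T^\natural(0)=0$, and
\[
c_V\cdot\chi\big(\bT_1\ZL(x_1)\cdots\bT_k\ZL(x_k)\big)=\frac{d}{ds}W_T^\natural(s)\Big|_{s=0}.
\]
If some $d_i>\nu$, both sides equal $W_T'(0,\varphi_1\otimes\cdots\otimes\varphi_k)$.
\end{theorem}

\begin{proof}
We may assume $d_1$ is largest. Define $\xi$ by \eqref{xi}. If $d_1\le\nu$, Theorem \ref{thm:eichler} applies to every factor, and the intersection number is
\[
\chi\big(\cZ(f_1[L_1])\cdots\cZ(f_k[L_k])\big)=\Int(\xi).
\]
If $d_1>\nu$, the last $k-1$ factors have total codimension at most $w$. Their product is $\cZ(\eta)$, where $\eta=(f_2[L_2])\cdots(f_k[L_k])$. By \eqref{geometric adjoint} and Theorem \ref{thm:eichler}, the intersection number is
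\[
\chi\big(\ZL(x_1)\cdot\bT_1^\vee\cZ(\eta)\big)=\chi\big(\ZL(x_1)\cdot\cZ(f_1^\vee\eta)\big)=\Int(\xi).
\]
In both cases $c_V\Int(\xi)=W_T'(0,\xi)$, by Theorem \ref{thm:unit} and Lemma \ref{lem:derivative}. Proposition \ref{prop:analytic} completes the proof.
\end{proof}

\subsection{Counterexamples}

It remains to prove Theorem \ref{thmA}(2) in all three cases.

\begin{lemma}\label{lem:isotropic}
If $d_i\le\nu$ for every $i$, there is a nondegenerate lattice $L=L_1\oplus\cdots\oplus L_k$ in $\bV$, with $L_i$ totally isotropic of rank $d_i$, such that $\Int(L)\ne0$.
\end{lemma}

\begin{proof}
Choose $\Lambda^\nu\subset\bV$. Its orthogonal complement is anisotropic. In it, choose nonzero orthogonal vectors $y_1,\ldots,y_{n-2\nu}$ of integral norm, and let $L$ be spanned by these and $\Lambda^\nu$.

In case (U) we can arrange that $L$ has valuation one, and then $\Int(L)=1$ by \eqref{base}. In cases (R) and (O), $\cZ(L)^{\mathrm{red}}$ is the union of the Bruhat-Tits strata of the vertex lattices containing $L$; see \cite[\S2.3]{LL} and \cite[\S4]{LZ2}. There is exactly one such vertex lattice, the sum of $\Lambda^\nu$ and the maximal lattice of the anisotropic complement. Its stratum is finite and nonempty. So $\cZ(L)$ is Artinian, and $\Int(L)$ is its length, which is positive.

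Let $e_j,e_j'$ be an isotropic basis of the $j$-th copy of $\Lambda$. For each $y_j$ choose a vector $u_j$ with $Q(u_j)=-Q(y_j)$ in the copy of $\Lambda$ whose index is congruent to $j$ modulo $\nu$. Then
\[
e_1,\ldots,e_\nu,\ e_1',\ldots,e_\nu',\ y_1+u_1,\ldots,y_{n-2\nu}+u_{n-2\nu}
\]
is a basis of $L$ consisting of isotropic vectors. Two of them are orthogonal unless their positions are congruent modulo $\nu$. Cut the list into consecutive blocks of lengths $d_1,\ldots,d_k$.
\end{proof}

\begin{theorem}\label{thm:counter}
If $d_i\le\nu$ for every $i$, there are $x$ and $f_1,\ldots,f_k$ such that $W_T(s,\varphi)=0$ for all $s$ and all $\varphi\in S(V^n)$, while the intersection number in Theorem \ref{thm:main} is nonzero.
\end{theorem}

\begin{proof}
Take $L$ as in Lemma \ref{lem:isotropic}. Only finitely many integral lattices contain it. After enlarging the $L_i$ inside their spans, we may therefore assume that $\Int(L)\ne0$, and that $\Int(L'_1\oplus\cdots\oplus L'_k)=0$ for every further enlargement.

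Let $x_i$ be a basis of $\pi^{-a}L_i$, and let each $f_i$ be the function of Lemma \ref{lem:leading}(2). By that lemma and the proof of Theorem \ref{thm:main}, the intersection number is a positive multiple of $\Int(L)$.

On the other hand $T=\pi^{-2a}T_L$. If the support of $\varphi^{[r]}$ meets $\tau^{-1}(T)$, there are $v\in V^n$ and $y\in(\Lambda^r)^n$ with
\[
\tau(\pi^av)=T_L-\pi^{2a}\tau(y).
\]
The matrix $\tau(y)$ is that of an integral form, and the isometry class of a nondegenerate form is open. If $a$ is large, independently of $r$, the right-hand side is isometric to $T_L$ and so is not represented by $V$. Thus $W_T(r,\varphi)=0$ for all $r\ge0$.
\end{proof}

\begin{example}
Consider \eqref{example}, with $p$ odd. Every Hermitian matrix congruent to $T$ modulo $\co$ has determinant of valuation $-3$. So $T$ is the moment matrix of a basis of $\bV$, and $W_T(s,\varphi)=0$ for all $\varphi\in S(V^3)$, as in the preceding proof.

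The function $f_2^{\mathrm{atom}}-f^\circ$ is a multiple of the unit element. By Lemma \ref{lem:leading}(1) and Theorem \ref{thm:eichler}, the translate of $\ZL(x_i)$ is $\ZL(\pi x_i)$ plus a multiple of $\ZL(x_i)$. Of the four resulting lattices, only the one spanned by $\pi x_1,\pi x_2,x_3$ is integral. It has valuation one, so the intersection number is $1$.
\end{example}

\subsection{The correction term}

We finish by restating the intersection formula in terms of the standard section.

\begin{corollary}\label{cor:correction}
In case \textup{(U)}, fix a partition and $f_1,\ldots,f_k\in\mathcal H(V)$, and put $\varphi=\varphi_1\otimes\cdots\otimes\varphi_k$. There is a $\varphi'\in S(\bV^n)$ such that, for all $x$ and $\bT_i$ as in Theorem \ref{thm:main},
\[
c_V\cdot\chi\big(\bT_1\ZL(x_1)\cdots\bT_k\ZL(x_k)\big)=W_T'(0,\varphi)+W_T(0,\varphi').
\]
\end{corollary}

\begin{proof}
If some $d_i>\nu$, take $\varphi'=0$. Otherwise apply Proposition \ref{prop:expansion} to $\varphi_i$, for every form on $(F')^{d_i}$. The lattices $L_0$ and $L_1$ in its proof can be chosen independently of the form. The expansion then depends only on the form modulo $\pi^b$ on $L_1$, and is zero unless $L_0$ is integral. Its coefficients are thus functions on a finite abelian group, which we expand in characters. This gives a finite sum
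\[
\varphi_1^{\langle r\rangle}\otimes\cdots\otimes\varphi_k^{\langle r\rangle}
=\sum_ja_j(r)\,\omega_r(g_j)\one_{(\Xi^{[r]})^n}.
\]
Here $a_j\in R\otimes\mathbb C$, the $g_j$ lie in the Siegel parabolic of $\mathrm U(n,n)$, and $\omega_r$ is the Weil representation attached to $V^{[r]}$.

Let $\Phi^0(s)$ be the standard section attached to $\one_{\Xi^n}$, and set
\[
\Phi^\natural(s)=\sum_ja_j(s)\,g_j\Phi^0(s).
\]
This section of the degenerate principal series does not depend on $T$. At $s=r$ it is the Siegel-Weil section of the function displayed above. Hence its Whittaker function is $W_T^\natural(s)$, and it agrees at $s=0$ with the standard section $\Phi_\varphi$.

Write $\Phi^\natural(s)=\Phi_\varphi(s)+s\Psi(s)$. By Kudla-Sweet \cite{KS}, the degenerate principal series at $s=0$ is the sum of the images of $S(V^n)$ and $S(\bV^n)$. So $\Psi(0)=\Phi_{\varphi''}(0)+\Phi_{\varphi'}(0)$, with $\varphi''\in S(V^n)$ and $\varphi'\in S(\bV^n)$. As $V$ does not represent $T$, we have $W_T(0,\varphi'')=0$. The claim now follows from Theorem \ref{thm:main}.
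\end{proof}

\end{document}
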